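# Minimal Lagrangian submanifolds in Kähler–Einstein manifolds of negative scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost every hypersurface of large degree $d$ in $\mathbb{CP}^{n+1}$ contains closed minimal Lagrangian submanifolds for its Kähler–Einstein metric. With probability tending to one, there are at least $cd^{n+1}$ disjoint ones, each diffeomorphic to a prescribed closed hypersurface of $\mathbb R^{n+1}$. We also construct closed minimal Lagrangians that are not totally geodesic in closed complex hyperbolic manifolds of every dimension. Both results rest on a stability theorem for the Lagrangian mean curvature flow whose constants depend neither on the volume of the Lagrangian nor on the ambient geometry away from it.

## 1. Introduction

Bryant [Br] showed that the equation for minimal Lagrangian submanifolds is overdetermined in a general Kähler manifold, but has many local solutions in a Kähler–Einstein manifold. Whether a given compact Kähler–Einstein manifold contains a *closed* solution is a basic open problem. It motivates both the variational theory of Schoen–Wolfson [SW] and the Lagrangian mean curvature flow of Smoczyk [S].

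When the scalar curvature is negative, the known closed examples have a special origin. They occur as real loci of real varieties [Br], in products of Riemann surfaces [L1], and as vanishing cycles near certain degenerations [R, BR]. They persist under small deformations of the ambient manifold [L2, LP]. To our knowledge, none of these constructions applies to a definite proportion of the hypersurfaces of degree $d$ as $d\to\infty$.

Our starting point is the following result on the generalized flow in cotangent bundles.

**Theorem 1.1** (Jin–Liu [JL]). *Let $X$ be a compact Riemannian manifold, and let $\hat\chi$ be a closed $1$-form with special Lagrangian graph in $T^*X$. If $|D^2u_0|$ is small enough, then the generalized Lagrangian mean curvature flow from the graph of $\hat\chi+du_0$ converges exponentially to the graph of $\hat\chi$.*

No curvature sign is needed here. Jin and Liu apply the maximum principle to a weighted sum of $|D^2u|^2$, $|Du|^2$ and a zeroth-order square, so that the good term of each order absorbs the curvature terms of the next. We apply this idea to the Lagrangian angle and use it to produce minimal Lagrangians where none is given in advance.

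Let $n\ge2$. Give the space of homogeneous polynomials $s$ of degree $d$ on $\mathbb C^{n+2}$ its unitarily invariant Gaussian measure. For $d>n+2$, a smooth hypersurface $X_s=\{s=0\}\subset\mathbb{CP}^{n+1}$ carries a unique Kähler–Einstein metric with $\mathrm{Ric}=-\omega$ [A, Y]. Our main result solves the existence problem for almost all of these manifolds.

**Theorem 1.2.** *Let $\Sigma\subset\mathbb R^{n+1}$ be a closed connected hypersurface. There is $c>0$ with the following property. Outside a set of polynomials whose measure tends to $0$ as $d\to\infty$, the Kähler–Einstein manifold $X_s$ contains at least $cd^{n+1}$ pairwise disjoint embedded minimal Lagrangians diffeomorphic to $\Sigma$.*

The order $d^{n+1}$ is optimal when $\chi(\Sigma)\ne0$. In that case disjoint Lagrangian copies of $\Sigma$ are homologically independent, and $b_n(X_s)=O(d^{n+1})$. Gayet [G] found the same number of Lagrangians with positive probability, without minimality and without reference to the Einstein metric.

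Our second result concerns closed complex hyperbolic manifolds. For $n\geq3$ we know of no earlier closed minimal Lagrangian in such a manifold that is not totally geodesic. Write $A$ for the second fundamental form and $H$ for the mean curvature.

**Theorem 1.3.** *Let $M$ be a closed complex hyperbolic $n$-manifold which is arithmetic of simplest type. The numbers $\max|A|$, taken over the closed connected immersed minimal Lagrangians in $M$, are dense in $[0,\infty)$. Infinitely many distinct positive values are attained within each of the following classes:*

1. *$\pi_1$-injective immersions of closed hyperbolic manifolds;*
2. *immersions of connected sums $N\#\overline N$ with $N$ closed hyperbolic. These are not aspherical when $n\ge3$.*

Both theorems use the following stability theorem.

**Theorem 1.4.** *Let $M$ be a compact Kähler–Einstein $n$-manifold with $\mathrm{Ric}=-\kappa\bar g$, $\kappa>0$. Let $F_0:L\to M$ be a Lagrangian immersion of a closed manifold with $|A|\le\Lambda$, where $\Lambda\geq 1$. Suppose that $|\bar\nabla^j\overline{Rm}|\le B_j$ for all $j\geq0$ on the $1$-neighbourhood of $F_0(L)$. For each $\sigma\in(0,1)$ there is $\varepsilon=\varepsilon(n,\kappa,\Lambda,(B_j),\sigma)>0$ such that the following holds.*

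*If $|H|\le\varepsilon$, then the mean curvature flow of $F_0$ exists for all time and converges exponentially in $C^\infty$ to a minimal Lagrangian immersion $F_\infty$ with*
$$\operatorname{dist}(F_0,F_\infty)\le\sigma,\qquad e^{-\sigma}g_0\le g_\infty\le e^{\sigma}g_0,\qquad |A_\infty|\le3\Lambda .$$
*If also $|\nabla A|+|\nabla^2A|\le\Lambda$ initially, then $\big||A_\infty|-|A_0|\big|\le\sigma$ pointwise.*

There are several earlier convergence theorems. Li [Li] assumes that $\int|H|^2$ is below a threshold depending on a volume bound. Lee–Tsai [LT] work near a given minimal Lagrangian. Fujihara–Kajigaya–Wood [FKW] treat symmetric flows in positive curvature. Theorem 1.3 needs independence of the volume, and Theorem 1.2 needs independence of the distant ambient geometry.

The first difficulty in Theorem 1.4 is that the angle is not single valued. We therefore work on the universal cover, where the negative Einstein constant pays for a polynomial weight.

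For Theorem 1.2 we follow the barrier method of Nazarov–Sodin [NS] and Gayet–Welschinger [GW]: near many points, $X_s$ resembles a fixed real model. The difficulty is that the Einstein metric is determined globally, and $X_s$ may be nearly singular elsewhere. We show that a weak transversality bound, decaying like a Gaussian, suffices to localize the metric. We then show that this bound is compatible with the rare event of resembling the model.

For Theorem 1.3 we insert invariant models, as in Castro–Montealegre–Urbano [CMU], between two totally geodesic Lagrangians. The use of wide collars in congruence covers goes back to Millson and Gromov–Thurston [GT].

We do not obtain existence in *every* Kähler–Einstein manifold, or in every hypersurface. That problem remains open.

Section 2 contains preliminaries. Section 3 gives the evolution equations, and Section 4 proves Theorem 1.4. Sections 5 and 6 prove Theorem 1.2, and Section 7 proves Theorem 1.3.

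## 2. Preliminaries

### 2.1. The Lagrangian mean curvature flow

Let $\alpha=\omega(H,\cdot)|_L$. This form is closed, and $|\nabla^j\alpha|=|\nabla^jH|$. The flow preserves the Lagrangian condition. In the setting of Theorem 1.4, the following standard formulas hold while it stays in the $1$-neighbourhood of $F_0(L)$ (see [S, Li]):
$$\partial_tg=-2\langle H,A\rangle,\qquad \partial_t\alpha=-dd^*\alpha-\kappa\alpha,\tag{2.1}$$
$$\big|\partial_t|A|\big|\le C\big(|\nabla^2\alpha|+(1+|A|^2)|\alpha|\big),\tag{2.2}$$
$$(\partial_t-\Delta)|A|^2\le C(1+|A|^4),\qquad(\partial_t-\Delta)|H|^2\le C(1+|A|^2)|H|^2.\tag{2.3}$$
If $A,\dots,\nabla^{j-1}A$ are bounded, then
$$(\partial_t-\Delta)|\nabla^jA|^2\le-|\nabla^{j+1}A|^2+C_j(1+|\nabla^jA|^2).\tag{2.4}$$
Hence a bound for $|A|$ on $[t-t_0,t]$ bounds every $|\nabla^jA|$ at time $t$, and the flow continues as long as $|A|$ is bounded. These estimates come from the maximum principle and do not involve the volume.

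### 2.2. The Kähler–Einstein metric of a hypersurface

Put $m=n+1$. Given $p\in\mathbb{CP}^m$, take unitary affine coordinates $w$ centred at $p$, and set
$$z=\sqrt d\,w,\qquad h_d=d\log\Big(1+\frac{|z|^2}d\Big),\qquad\omega_d=i\partial\bar\partial h_d,\qquad\rho=\frac{|z|^2}{1+|z|^2/d}.$$
Thus $\omega_d=d\,\omega_{FS}$. The function $\rho$ is smooth on $\mathbb{CP}^m$ and comparable to the squared $\omega_d$-distance from $p$. Moreover $\sqrt\rho$ is uniformly Lipschitz, and $|i\partial\bar\partial\rho|_{\omega_d}\le C$.

A section $s$ of $\mathcal O(d)$ is represented in this chart by a polynomial $f(z)$. Its pointwise norm is $\|s\|=|f|e^{-h_d/2}$. Using the Chern connection and $\omega_d$, define
$$\tau(s)=\|s\|^2+\|\nabla s\|^2 .$$
We allow $d=\infty$. Then the ambient space is $\mathbb C^m$, we have $h_\infty=\rho=|z|^2$, and sections are entire functions.

If $\tau(s)>0$ everywhere, then $X_s$ is smooth. Let $\hat\omega=\frac{d-n-2}{d}\,\omega_d$. On $X_s$, the volume form $\omega_d^n/\tau$ is a constant multiple of
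$$(1+|z|^2/d)^{d-n-2}\,|\mathrm{Res}(dz/f)|^2,$$
so its Ricci form is $-\hat\omega$. The Kähler–Einstein metric is therefore $\omega=\hat\omega+i\partial\bar\partial\varphi$, where
$$\omega^n=e^{\varphi}\,\tau^{-1}\,\omega_d^n.\tag{2.5}$$

### 2.3. A periodic model

**Lemma 2.1.** *There are a lattice in $\mathbb C^m$ and an entire function $f_*$ with the following properties.*

1. *The functions $\|f_*\|$ and $\tau(f_*)$ are periodic, and $\tau(f_*)>0$.*
2. *On $Z=\{f_*=0\}$, equation (2.5) with $d=\infty$ and $\hat\omega=\omega_\infty$ has a periodic solution $\varphi_*$.*
3. *For $\omega_*=\omega_\infty+i\partial\bar\partial\varphi_*$, there is an embedded totally geodesic Lagrangian $\Sigma_*\subset Z$ diffeomorphic to $\Sigma$.*

*Proof.* Approximate a defining function of $\Sigma$ in $C^1$ by a real polynomial $P$. Then $\{P=0\}\subset\mathbb R^m$ has a regular compact component diffeomorphic to $\Sigma$. This property is open under local $C^1$ perturbations.

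For $\lambda$ in the lattice $\sqrt{2\pi\ell}\,(\mathbb Z+i\mathbb Z)^m$, $\ell\geq2$, put
$$(T_\lambda f)(z)=e^{z\cdot\bar\lambda-|\lambda|^2/2}f(z-\lambda).$$
This is an action of the lattice, and $\|T_\lambda f\|(z)=\|f\|(z-\lambda)$. The invariant functions are the sections of a line bundle with curvature $\omega_\infty$ on the quotient torus. This bundle is a product of bundles of degree $2\ell$ on elliptic curves, so it is very ample.

The invariant function $\sum_\lambda T_\lambda P$ is real on $\mathbb R^m$ and tends to $P$ locally uniformly as $\ell\to\infty$. Fix $\ell$ large. Real sections are Zariski dense, so by Bertini's theorem a small real perturbation $f_*$ has a smooth divisor $D$. It still has a real component $\Sigma_*\cong\Sigma$.

The theorem of Aubin and Yau on $D$ gives $\varphi_*$. By uniqueness, complex conjugation is an antiholomorphic isometry of $\omega_*$. Hence $\Sigma_*$ is a totally geodesic Lagrangian. ∎

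We fix $f_*$ and set $c_0=\frac18\min\{1,\inf\tau(f_*)\}$.

## 3. Evolution equations along the Lagrangian mean curvature flow

Let $\widetilde L$ be the universal cover of a component of $L$. Fix $x_0\in\widetilde L$ and a time $t_0$. At time $t_0$, let $\theta$ be the primitive of $\alpha$ with $\theta(x_0)=0$. Extend it by $\partial_t\theta=-d^*\alpha-\kappa\theta$. By (2.1) we have $d\theta=\alpha$ at all later times, and so
$$(\partial_t-\Delta)\theta=-\kappa\theta.\tag{3.1}$$

**Lemma 3.1.** *Suppose that $|\nabla^jA|\le C_j$ for all $j$ on $[t_0,T)$. For each $q\geq 1$ there are constants $K_0,\dots,K_q\geq1$, depending only on $q$, $n$, $(C_j)$ and $(B_j)$, such that*
$$Q=\sum_{j=0}^qK_j|\nabla^j\theta|^2\quad\text{satisfies}\quad(\partial_t-\Delta)Q\le-2\kappa Q .$$

*Proof.* By (3.1),
$$(\partial_t-\Delta)\theta^2=-2|\nabla\theta|^2-2\kappa\theta^2 .$$
For $j\ge1$, commute $\nabla^j$ with $\partial_t-\Delta$. This produces the terms
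$$\big(\nabla^{j-i}Rm_L+\nabla^{j-i}\partial_tg\big)*\nabla^i\theta,\qquad1\le i\le j.$$
Their coefficients are bounded, by the Gauss equation and (2.1). Hence
$$(\partial_t-\Delta)|\nabla^j\theta|^2\le-2|\nabla^{j+1}\theta|^2-2\kappa|\nabla^j\theta|^2+D_j\sum_{i=1}^j|\nabla^i\theta|^2 .$$
Take $K_q=1$, and choose the others in decreasing order so that $2K_{i-1}\ge\sum_{j\ge i}K_jD_j$. The negative term from order $i-1$ then absorbs all positive multiples of $|\nabla^i\theta|^2$. ∎

## 4. The long-time existence and exponential convergence

### 4.1. A weighted maximum principle

Let $r$ be the $g_t$-distance from $x_0$ in $\widetilde L$.

**Lemma 4.1.** *Suppose that $|A|\le3\Lambda$ and $|H|\le\kappa/(48\Lambda)$ on $[t_0,T)$. Let $Q\ge0$ satisfy $(\partial_t-\Delta)Q\le-2\kappa Q$, with $Q=O(1+r^2)$ on compact time intervals. If $Q\le\beta(1+r^2)$ at time $t_0$, then*
$$Q(x_0,t)\le C\beta e^{-\kappa(t-t_0)},\qquad C=C(n,\kappa,\Lambda,B_0).$$

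*Proof.* Let $\psi=(B+r^2)^2$ with $B\ge1$. By (2.1) we have $\partial_tr\ge-\kappa r/16$, so $\partial_t\psi\ge-\kappa\psi/4$. The curvature of $L$ is bounded, so Laplacian comparison gives $\Delta r^2\le C_1(1+r)$. For $B$ large it follows that
$$\Delta\psi\le\big(2C_1(1+r)+8\big)(B+r^2)\le\tfrac\kappa2\psi .$$
Thus $(\partial_t-\Delta)\psi\ge-\frac34\kappa\psi$. At the cut locus this holds in the barrier sense, by Calabi's trick.

The function $v=e^{\kappa(t-t_0)}Q/\psi$ tends to zero at spatial infinity. Suppose that its maximum over $\widetilde L\times[t_0,T']$, $T'<T$, is positive and is attained at a time after $t_0$. At that point,
$$-\kappa v\psi\ge(\partial_t-\Delta)(v\psi)\ge v(\partial_t-\Delta)\psi\ge-\tfrac34\kappa v\psi,$$
which is impossible. Hence $v\le\beta$. Evaluating at $x_0$ gives the claim with $C=B^2$. ∎

### 4.2. Proof of Theorem 1.4

Constants below do not depend on $\varepsilon$.

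By (2.3) there is $t_0\in(0,1]$ such that $|A|\le2\Lambda$ and $|H|\le2\varepsilon$ on $[0,t_0]$. Under the additional hypothesis, (2.4) also bounds $|\nabla^2A|$ on this interval. By (2.2) we may then decrease $t_0$ so that $|A|$ changes by at most $\sigma/2$ on $[0,t_0]$.

Let $[0,T)$ be the maximal interval on which the flow exists, stays in the $1$-neighbourhood of $F_0(L)$, and satisfies
$$|A|\le3\Lambda,\qquad|H|\le\kappa/(48\Lambda).$$
For small $\varepsilon$ we have $T>t_0$. On $[t_0,T)$, every $|\nabla^jA|$ is bounded independently of $T$.

For any tensor $S$ on a closed manifold,
$$\sup|\nabla^jS|^2\le C\sup|S|\,\sup|\nabla^{2j}S|,$$
with $C$ depending only on $j$ and the type and dimension. For $j=1$ this follows by restricting to geodesics, and the general case follows by iteration. Thus $|\nabla^j\alpha|^2\le C_j\varepsilon$ at time $t_0$. Also $|\theta|\le2\varepsilon r$ at that time.

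The function $Q$ of Lemma 3.1 therefore satisfies $Q\le C\varepsilon(1+r^2)$ at time $t_0$. It grows at most quadratically at later times, because the derivatives of $\theta$ descend to $L$. Apply Lemma 4.1. Since $x_0$ and $q$ are arbitrary,
$$|\nabla^j\alpha|\le C_j\,\varepsilon^{1/2}e^{-\kappa t/2}\qquad\text{on }[t_0,T),\quad j\ge0.\tag{4.1}$$

Integrate $\partial_tF=H$, (2.1) and (2.2) in time. On $[t_0,T)$, the position, the logarithm of the metric, and $|A|$ each change by at most $C\varepsilon^{1/2}$. For small $\varepsilon$, all conditions defining $T$ hold with a fixed margin, so $T=\infty$.

By (4.1), the flow converges exponentially in $C^\infty$ to a Lagrangian immersion with $H=0$. The stated bounds follow after decreasing $\varepsilon$. ∎

## 5. Local convergence of the Kähler–Einstein metrics

**Proposition 5.1.** *Let $d_j\to\infty$ and $\mu_j\to0$. Let $s_j$ be sections of $\mathcal O(d_j)$ whose representatives $f_j$ converge to $f_*$ locally uniformly on $\mathbb C^m$. Assume that*
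$$\tau(s_j)\ge c_0e^{-\mu_j\rho}\quad\text{on }\mathbb{CP}^m.\tag{5.1}$$
*Then $X_{s_j}\to Z$ smoothly on compact subsets of $\mathbb C^m$, and the solutions $\varphi_j$ of (2.5) converge to $\varphi_*$ smoothly on compact subsets.*

*Proof.* The hypersurfaces converge because $df_*\ne0$ on $Z$. We drop the index $j$, and take it so large that
$$\hat\omega-\mu\,i\partial\bar\partial\rho\ge\tfrac12\omega_d.\tag{5.2}$$
Put $u=\varphi+\mu\rho$.

*Step 1: a global lower bound.* At a minimum of $u$ on $X_s$, (5.2) gives $\omega\ge\frac12\omega_d$. By (2.5) and (5.1), $e^\varphi\ge2^{-n}c_0e^{-\mu\rho}$ there. Hence
$$u\ge\log(2^{-n}c_0)\quad\text{on }X_s.\tag{5.3}$$

*Step 2: a local upper bound.* Fix $x\in\mathbb C^m$ and let $b=1-|z-x|^2$. Consider a maximum of $\varphi+2n\log b$ on $X_s\cap\{b>0\}$. There,
$$i\partial\bar\partial\varphi\le-2n\,i\partial\bar\partial\log b\le Cb^{-2}\omega_d.$$
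Equation (2.5) gives $e^\varphi b^{2n}\le C\tau$ at that point. Since $\tau(f_*)$ is bounded, we obtain $\varphi\le C$ on each compact set for large $j$. The constant does not depend on the compact set.

*Step 3: the metric.* Let $S=\operatorname{tr}_\omega\omega_d$ and $\Delta_\omega=\operatorname{tr}_\omega i\partial\bar\partial$. We have $\mathrm{Ric}(\omega)=-\omega$, and the bisectional curvature of $\omega_d$ is at most $C/d$. The Chern–Lu inequality for the inclusion $X_s\to\mathbb{CP}^m$ gives
$$\Delta_\omega\log S\ge-1-CS/d .$$
This uses no curvature bound for the induced metric on $X_s$. By (5.2), $\Delta_\omega u\le n-S/2$. For large $d$, therefore,
$$\Delta_\omega(\log S-u)\ge S/4-(n+1).$$
The maximum principle on $X_s$ yields $S\le4(n+1)e^{u-\min u}$.

By Steps 1 and 2, $S$ is bounded on compact sets. So is $\omega^n/\omega_d^n=e^\varphi/\tau$. Thus $C^{-1}\omega_d\le\omega\le C\omega_d$ on compact sets.

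In particular $\varphi$ and its Laplacian are locally bounded, so the right side of (2.5) is locally bounded in $C^\gamma$ for some $\gamma>0$. The Evans–Krylov estimate for the complex Monge–Ampère equation with bounded Laplacian and Hölder right side [TWWY] gives local $C^{2,\gamma'}$ bounds. Schauder estimates then bound all derivatives.

*Step 4: the limit.* A subsequence converges locally smoothly to a solution $\varphi_\infty$ of (2.5) on $Z$. It is bounded, by (5.3), Step 2 and $\mu_j\to0$. The bounded function $v=\varphi_\infty-\varphi_*$ satisfies
$$(\omega_*+i\partial\bar\partial v)^n=e^v\omega_*^n,\qquad\omega_*+i\partial\bar\partial v>0.$$
By periodicity, $\omega_\infty\le C\omega_*$ on $Z$. At a maximum of $v-\delta|z|^2$ we get $v\le n\log(1+C\delta)$. At a minimum of $v+\delta|z|^2$ we get $v\ge n\log(1-C\delta)$. Letting $\delta\to0$ gives $v=0$. So the whole sequence converges to $\varphi_*$. ∎

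Let $R_0=1+\max_{\Sigma_*}|z|$.

**Proposition 5.2.** *There are $\mu,\delta_1,R_1,d_1>0$ with the following property. Suppose that $d\ge d_1$ and that, in the chart at some point $p$,*
$$\sup_{|z|\le R_1}|f-f_*|<\delta_1,\qquad\tau(s)\ge c_0e^{-\mu\rho}\ \text{ on }\mathbb{CP}^m.\tag{5.4}$$
*Then $X_s\cap\{|z|<R_0\}$ contains an embedded minimal Lagrangian diffeomorphic to $\Sigma$.*

*Proof.* If not, there is a sequence of counterexamples satisfying the hypotheses of Proposition 5.1. On a large relatively compact neighbourhood of $\Sigma_*$ in $Z$, there are embeddings $\Pi_j$ into $X_{s_j}$ converging smoothly to the inclusion. The pulled-back complex structures and Einstein metrics converge smoothly to those of $(Z,\omega_*)$.

The Kähler potentials converge as well, so $\Pi_j^*\omega_j-\omega_*=d\gamma_j$ with $\gamma_j\to0$ smoothly. By Moser's argument, $X_{s_j}$ contains Lagrangians $\Sigma_j$ converging smoothly to $\Sigma_*$. Since $\Sigma_*$ is totally geodesic, $\sup_{\Sigma_j}|A|\to0$.

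The metric $\omega_*$ is complete. Hence the $1$-neighbourhoods of the $\Sigma_j$ lie in a fixed compact set, where all derivatives of the ambient curvature are uniformly bounded. Theorem 1.4 therefore applies for large $j$, with $\Lambda=1$ and any fixed $\sigma$.

The resulting minimal immersion has $|A|\le3$, so it is injective on intrinsic balls of a fixed radius. Points that are farther apart have images in $\Sigma_j$ a definite distance apart, and each moves by at most $\sigma$. For small $\sigma$, the immersion is thus an embedding into $\{|z|<R_0\}$. This is a contradiction. ∎

We fix these constants from now on.

## 6. Minimal Lagrangians in random hypersurfaces

### 6.1. Transversality

Normalize the Gaussian section by $\mathbb E\|s\|^2=1$. In any of our charts,
$$f(z)=\sum_{|\nu|\le d}a_\nu\Big(\frac{d!}{(d-|\nu|)!\,d^{|\nu|}\,\nu!}\Big)^{1/2}z^\nu,$$
where the $a_\nu$ are independent standard complex Gaussians. As $d\to\infty$, this converges in law, locally uniformly, to the Bargmann–Fock function $\sum a_\nu z^\nu/\sqrt{\nu!}$. That function is our Gaussian section for $d=\infty$.

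By homogeneity, $(s(x),\nabla s(x))$ is a standard Gaussian vector in $\mathbb C^{m+1}$ at every point $x$. Constants in this subsection are uniform for all large $d\le\infty$.

**Lemma 6.1.** *Let $K\geq1$ and $R\ge0$.*

*(a) With probability at least $1-C/K$, we have $\|s\|\le K(1+\rho)^{1/4}$ everywhere.*

*(b) Let $\tilde s=s_0+\delta s$, where $s_0$ is a fixed section and $0<\delta\le1$. Consider the event that $\|\tilde s\|\le K(1+\rho)$ everywhere and $\tau(\tilde s)<e^{-\mu\rho}$ somewhere in $\{\rho\ge R^2\}$. Its probability is at most*
$$C_\mu K^{2m}\delta^{-2m-2}e^{-\mu R^2/2}.$$

*Proof.* Cover the ambient space by unit balls $U_i$ with separated centres, and let $\rho_i=\inf_{U_i}\rho$. At most $C(1+r)^{2m}$ indices have $\rho_i\le r^2$.

(a) The mean value inequality gives $\mathbb E\sup_{U_i}\|s\|^{4m+4}\le C$. By Markov's inequality, the probability of failure is at most
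$$CK^{-4m-4}\sum_i(1+\rho_i)^{-m-1}\le C/K.$$

(b) Put $t_i=e^{-\mu\rho_i/2}$ and $M_i=K(1+\rho_i)$. Suppose that the growth bound holds and that $\tau(\tilde s)<t_i^2$ at a point of $U_i$. By the Cauchy estimates, $\sqrt{\tau(\tilde s)}$ is $CM_i$-Lipschitz on the doubled ball. So $\tau(\tilde s)\le4t_i^2$ on a subset of that ball of volume at least $c(t_i/M_i)^{2m}$.

At each point, the Gaussian density bound gives
$$\mathbb P\big(\tau(\tilde s)\le4t_i^2\big)\le C(t_i/\delta)^{2m+2}.$$
By Fubini's theorem and Markov's inequality, our supposition has probability at most $CM_i^{2m}\delta^{-2m-2}t_i^2$. Now sum over the balls that meet $\{\rho\ge R^2\}$. They satisfy $\sqrt{\rho_i}\ge R-C$. ∎

**Lemma 6.2.** *For the Bargmann–Fock function, the event*
$$\sup_{|z|\le R_1}|f-f_*|<\delta_1,\qquad\tau(f)>2c_0e^{-\mu|z|^2}\ \text{ on }\mathbb C^m$$
*has positive probability $\pi_0$.*

*Proof.* Let $\mathcal B$ be the separable Banach space of entire functions with $\|f\|=o(1+|z|)$, with norm
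$$[f]=\sup\frac{\|f\|}{1+|z|}.$$
By Lemma 6.1(a), the Bargmann–Fock function defines a centred Gaussian measure on $\mathcal B$. The support of such a measure is the closure of its Cameron–Martin space [Bo, Theorem 3.6.1]. Here that space is the Fock space $\{\int\|f\|^2<\infty\}$.

For $a<1$, the function $f_*(az)$ lies in the Fock space. As $a\uparrow1$, these functions converge to $f_*$ locally uniformly, with uniformly bounded pointwise norms. So they converge in $\mathcal B$, and $f_*$ lies in the support.

Let $R$ be large and $\delta=R^{-2}$. Write
$$f=\sqrt{1-\delta^2}\,f'+\delta f'',$$
with $f',f''$ independent Bargmann–Fock functions. The event $[\sqrt{1-\delta^2}f'-f_*]<\delta$ has positive probability. Condition on any $f'$ in this event.

Choose $K_0$ so that $[f'']\le K_0$ with probability at least $3/4$. When this holds,
$$\|f-f_*\|\le(K_0+1)R^{-2}(1+|z|)\quad\text{on }\mathbb C^m.\tag{6.1}$$
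For large $R$, this gives the required closeness on $\{|z|\le R_1\}$. By the Cauchy estimates, it also gives $\tau(f)\ge4c_0$ on $\{|z|\le R\}$.

Finally, (6.1) implies $\|f\|\le K(1+\rho)$ with $K$ independent of $R$. Apply Lemma 6.1(b) to $f''$. The conditional probability that $[f'']\le K_0$ and that $\tau(f)\ge e^{-\mu|z|^2}$ on $\{|z|\ge R\}$ is at least
$$\tfrac34-CR^{4m+4}e^{-\mu R^2/2}.$$
This is positive for large $R$. ∎

### 6.2. Proof of Theorem 1.2

Choose points $p_1,\dots,p_N\in\mathbb{CP}^m$, with $N\ge c_1d^m$, whose coordinate balls $\{|z|\le R_0\}$ are disjoint. Let $f_i$ represent $s$ in the chart at $p_i$, and let $\rho^{(i)}$ be the corresponding function $\rho$.

Fix a large $R$. Let $O_R$ be the set of entire functions $f$ such that
$$\sup_{|z|\le R_1}|f-f_*|<\delta_1,\qquad\tau(f)>2c_0e^{-\mu|z|^2}\ \text{ on }\{|z|\le R+1\},$$
where $\tau$ is computed with $d=\infty$. This set is open for locally uniform convergence. By Lemma 6.2, its Bargmann–Fock measure is at least $\pi_0$. Choose a continuous functional $\chi$ with $0\le\chi\le1_{O_R}$ and Bargmann–Fock expectation at least $\pi_0/2$.

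The correlation of $s(x)$ and $s(y)$ has modulus $\cos^d\vartheta$, where $\vartheta$ is the angle between the lines $x$ and $y$. It tends to zero as their $\omega_d$-distance tends to infinity. Thus, when $d$ and the distance from $p_i$ to $p_j$ both tend to infinity, $(f_i,f_j)$ converges in law to a pair of independent Bargmann–Fock functions.

For each fixed distance, only $O(N)$ pairs $(p_i,p_j)$ lie within that distance. It follows that the variance of $N^{-1}\sum_i\chi(f_i)$ tends to zero. By Chebyshev's inequality, with probability tending to one,
$$\#\{i:f_i\in O_R\}\ge\pi_0N/4.\tag{6.2}$$

The function $\tau$ is a positive quadratic form in the $1$-jet of $f$. As $d\to\infty$, this form and the function $\rho$ converge uniformly on $\{|z|\le R+1\}$. So, for large $d$, the condition $f_i\in O_R$ implies
$$\tau(s)\ge c_0e^{-\mu\rho^{(i)}}\quad\text{on }\{\rho^{(i)}\le R^2\}.$$

Call $i$ *bad* if $\tau(s)<e^{-\mu\rho^{(i)}}$ somewhere in $\{\rho^{(i)}\ge R^2\}$. By Lemma 6.1 with $s_0=0$, $\delta=1$ and $K=R$, each index is bad with probability at most
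$$\eta(R)=C/R+C_\mu R^{2m}e^{-\mu R^2/2}.$$
By Markov's inequality, fewer than $\pi_0N/8$ indices are bad, except with probability at most $8\eta(R)/\pi_0$.

Combining this with (6.2), at least $\pi_0N/8$ indices satisfy (5.4), except with probability at most $8\eta(R)/\pi_0+o(1)$. By Proposition 5.2, each such index gives a minimal Lagrangian, and these are disjoint.

The constant $c=\pi_0c_1/8$ does not depend on $R$, and $\eta(R)\to0$ as $R\to\infty$. This proves Theorem 1.2. ∎

## 7. Minimal Lagrangians in complex hyperbolic manifolds

We normalize the holomorphic sectional curvature of $\mathbb{CH}^n$ to be $-4$, and write $c_n=\sqrt{(n-1)(n+2)}$.

### 7.1. Invariant models

Let $k\in\{1,n\}$, and split $\mathbb C^{n,1}=\mathbb C^{n-k,1}\oplus\mathbb C^k$. For $y$ in the hyperboloid $\mathbb H^{n-k}$ and $\xi\in S^{k-1}$, set
$$\Psi(y,\xi,r,\phi)=\big[\cosh r\;y,\ \sinh r\;e^{i\phi}\xi\big]\in\mathbb{CH}^n.$$
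The metric pulls back to
$$dr^2+\sinh^2r\cosh^2r\,d\phi^2+\cosh^2r\,dy^2+\sinh^2r\,d\xi^2,$$
and the Kähler form pulls back to a multiple of $dr\wedge d\phi$. So every regular curve in $\{(r,\phi):r>0\}$ defines an immersed Lagrangian.

Let $e_1$ be the unit tangent of the curve, and let $\beta$ be its angle with $\partial_r$. By the $O(n-k,1)\times O(k)$ symmetry, the only nonzero components of the cubic form $h=\langle A,J\cdot\rangle$ are, up to permutation,
$$h_{111}=\dot\beta+(\coth r+\tanh r)\sin\beta,\qquad h_{1aa}=\begin{cases}\tanh r\,\sin\beta,&k=1,\\ \coth r\,\sin\beta,&k=n,\end{cases}\tag{7.1}$$
for $2\le a\le n$. Since $\dot r=\cos\beta$, the Lagrangian is minimal exactly when $W(r)\sin\beta$ is constant, where
$$W=\sinh^kr\,\cosh^{n-k+1}r.$$

For $r_0>0$, take the complete solution with $W\sin\beta=W(r_0)$. It has two ends and minimum radius $r_0$. We have $d\phi/dr=\tan\beta/(\sinh r\cosh r)$. Using $\beta$ as the variable, the total change of $\phi$ is
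$$\Phi(r_0)=2\int_0^{\pi/2}\frac{d\beta}{k+(n+1)\sinh^2r(\beta)},\qquad W(r(\beta))=\frac{W(r_0)}{\sin\beta}.$$
Thus $\Phi$ is a decreasing homeomorphism from $(0,\infty)$ onto $(0,\pi/k)$. We normalize the curve so that $\phi$ tends to $0$ and $\Phi$ at its ends. By (7.1),
$$\max|A|=c_n\tanh r_0\quad(k=1),\qquad\max|A|=c_n\coth r_0\quad(k=n).\tag{7.2}$$

On each end, $\phi(r)$ approaches its limit at the rate $e^{-(n+3)r}$, together with all derivatives. Use a cutoff function on $[R,R+1]$ to make $\phi$ equal to its limit for $r\ge R+1$. On the cutoff region, $\beta$ and its derivatives are $O(e^{-(n+1)R})$. For large $R$, the modified Lagrangian therefore still satisfies (7.2), and
$$|A|+|\nabla A|+|\nabla^2A|\le\Lambda(r_0),\qquad|H|\le Ce^{-(n+1)R}.\tag{7.3}$$
For $r\ge R+1$, its ends lie in $P=\mathbb{RH}^n$ and in $\gamma P$, where $\gamma=\operatorname{diag}(I,e^{i\Phi}I_k)$. These two subspaces meet along $Y=\mathbb H^{n-k}$, and $r$ is the distance from $Y$.

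### 7.2. Proof of Theorem 1.3

Simplest type means the following. There are a CM extension $E/F$ with $F\ne\mathbb Q$, and a diagonal Hermitian form on $E^{n+1}$ which has signature $(n,1)$ at one place and is definite at the others. The manifold is $M=\Gamma\backslash\mathbb{CH}^n$, with $\Gamma$ torsion free and commensurable with the integral unitary group of this form.

Let $G$ be the integral orthogonal group of the corresponding diagonal form over $F$, restricted to the elements preserving the upper sheet. It acts cocompactly on $P$. The stabilizer of $Y$ in $G$ acts cocompactly on $Y$.

The elements of $E$ of norm one are dense in the unit circle. Hence $e^{i\Phi(r_0)}\in E$ for a dense set of $r_0$. Fix such an $r_0$. Then $\gamma$ is $E$-rational, so it commensurates $\Gamma$.

Let $G(\ell)$ be the principal congruence subgroup of level $\ell$. Given $R$, we claim that for large $\ell$ and every $\lambda\in G(\ell)$,
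$$\lambda Y=Y\quad\text{or}\quad\operatorname{dist}(\lambda Y,Y)>2R+4.\tag{7.4}$$
Let $\iota=\operatorname{diag}(I,-I_k)\in G$, whose fixed set in $P$ is $Y$. If the distance in (7.4) is at most $2R+4$, then $\lambda\iota\lambda^{-1}\iota\in G(\ell)$ moves some point by at most $4R+8$. By cocompactness, only finitely many conjugacy classes in $G$ do so. For large $\ell$, the only one meeting $G(\ell)$ is trivial. Hence $\lambda\iota\lambda^{-1}=\iota$, and $\lambda Y=Y$.

Put
$$G'=G(\ell)\cap\Gamma\cap\gamma^{-1}\Gamma\gamma,\qquad N=G'\backslash P,$$
and let $G'_Y$ be the stabilizer of $Y$ in $G'$. The identity map and $\gamma$ induce two totally geodesic Lagrangian immersions $N\to M$. By (7.4), the tube $U=G'_Y\backslash\{r<R+1\}$ embeds in $N$.

The modified model is $G'_Y$-invariant, and $G'_Y\subset\Gamma$ commutes with $\gamma$. So the quotient of its part $\{r\le R+1\}$ maps to $M$ and joins the two immersed copies of $N\setminus U$ smoothly. We obtain a Lagrangian immersion of the double of $N\setminus U$. Let $L$ be a component of this double. It contains a neck, so it satisfies (7.2) and (7.3).

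The volume of $L$ is not controlled as $R\to\infty$, but Theorem 1.4 does not depend on it. Given $\sigma>0$, take $R$ large. We obtain a minimal Lagrangian immersion of $L$ for which $\max|A|$ is within $\sigma$ of the value in (7.2). These values are dense in $(0,c_n)$ for $k=1$ and in $(c_n,\infty)$ for $k=n$. This proves the density statement.

If $k=n$, then $U$ is a ball and $L=N\#\overline N$. This gives class (2).

If $k=1$, then $L$ is the double of a compact hyperbolic manifold with totally geodesic boundary, so it admits a hyperbolic metric. For small $r_0$ and $\sigma$ we have $0<\max|A|<1$. Every nontrivial conjugacy class of $\pi_1(L)$ contains a closed geodesic of the induced metric, and its image has geodesic curvature less than $1$. The sectional curvature of $\mathbb{CH}^n$ is at most $-1$, so every closed curve there has geodesic curvature greater than $1$ somewhere. Hence the image does not lift to a closed curve, and the immersion is $\pi_1$-injective. This gives class (1). ∎
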